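\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.6em}{0.6em}\medskip}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cH}{\mathcal H}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Galerkin Methods of Optimal Order with Few Shape Functions\\
for Elliptic Problems with Rough Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Galerkin methods for $-\dv(\alpha\nabla u)=f$ are studied for a coefficient that is only bounded, measurable and uniformly positive definite. Polynomial elements can then converge arbitrarily slowly, and the known methods of optimal order need a power of $|\log h|$ shape functions on each element. We prove that a fixed finite number of solutions with random right-hand sides, multiplied by the hat functions, give the error $O(h^{k+1-\varepsilon})$ for all $f\in H^k$, on every quasi-uniform mesh and in every dimension. The exact order $h^{k+1}$ is attained with a bounded number of shape functions per element in two dimensions. In higher dimensions it is attained with $O(\log\log(1/h))$ shape functions for every $h$, and with a bounded average number for most $h$. These rates hold for the four-field extended Galerkin formulation with arbitrary face spaces and penalty parameters. The main tool is a sharp bound for the Kolmogorov widths of $\alpha$-harmonic functions.
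\end{abstract}

\section{Introduction}\label{sec:intro}

This paper constructs finite element spaces of small local dimension whose order of convergence does not depend on any smoothness of the coefficient. The problem under study is
\begin{equation}\label{eq:pde}
-\dv(\alpha\nabla u)=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Here $\Omega\subset\R^d$, $d\ge2$, is a bounded Lipschitz polyhedron, and $\alpha$ is a measurable symmetric matrix with eigenvalues in $[\alpha_0,\alpha_1]$, $\alpha_0>0$. Nothing else is assumed about $\alpha$. We write $u=Sf$, $c=\alpha^{-1}$ and $\bm p=-\alpha\nabla u$.

The conforming, mixed, discontinuous Galerkin (DG), hybridizable DG (HDG) and weak Galerkin (WG) methods for \eqref{eq:pde} have been brought into common frameworks in \cite{ABCM,CGL,HWWX}. Hong, Wu and Xu \cite{HWX} obtained them from one formulation with four fields, and proved inf-sup conditions that are uniform in the discretization and penalty parameters. Their stability results allow a rough $\alpha$. Their error bound of order $h^{k+1}$, like that of every polynomial method, needs Sobolev regularity of $u$ and $\bm p$. For rough $\alpha$ this regularity fails, and polynomial elements can converge arbitrarily slowly \cite{BO00}.

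It is therefore natural to ask whether the order can be recovered with other shape functions while the structure of a finite element method is kept. This means a bounded number of functions per element, each supported in a vertex patch. The question goes back to Babu\v{s}ka and Osborn \cite{BO83}, who solved it in one dimension. Coefficients that vary in one direction were treated in \cite{BCO}. Harmonic coordinates \cite{OZ} and other global fields \cite{EGHE} lead to methods of this structure, with error estimates under additional hypotheses on the fields.

For general $\alpha$, all results known to us lose a power of $|\log h|$. The basis of Grasedyck, Greff and Sauter \cite{GGS} has $O(|\log h|^{d+1})$ functions per vertex. The optimal local spaces of Babu\v{s}ka and Lipton \cite{BL}, with the improved estimate of Ma \cite{Ma}, need $O(|\log h|^{d})$. In the localized orthogonal decomposition \cite{MP,Maier} and related methods \cite{Owhadi}, $O(|\log h|^d)$ basis functions overlap on each element. Hauck and Peterseim \cite{HP} conjectured, with numerical support, that $O(|\log h|^{d-1})$ can be reached.

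The key step of our analysis concerns the restriction of $\alpha$-harmonic functions from a ball of radius $R$ to a concentric ball of radius $r$. The estimates in \cite{BH,BL,GGS,Ma} pass through a chain of intermediate balls and add new functions at each step. We follow $n$-dimensional volumes along the chain instead, so the dimension does not grow. This use of determinants comes from the work of Colding and Minicozzi \cite{CM} and Li \cite{Li} on harmonic functions of polynomial growth. It leads to the following results.

\begin{enumerate}
\item Let $k\ge0$ and $\varepsilon>0$. Solve \eqref{eq:pde} for $n$ Gaussian random right-hand sides, where $n$ depends only on $d$, $\alpha_1/\alpha_0$, $k$ and $\varepsilon$. Call the solutions $u_1,\dots,u_n$. On a quasi-uniform mesh, let $V_h^c$ be spanned by the interior hat functions and the products of all hat functions with $u_1,\dots,u_n$. Then, almost surely,
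\[
\inf_{v\in V_h^c}\|\nabla(Sf-v)\|_0\le Ch^{k+1-\varepsilon}\|f\|_k
\qquad\text{for all } f\in H^k(\Omega)\text{ and all } h .
\]
The same $n$ functions serve every mesh (Theorem \ref{thm:random}).

\item With other local spaces one can take $\varepsilon=0$ (Theorem \ref{thm:limit}). For $d=2$ the number of shape functions per element is bounded. For $d\ge3$ it is $O(\log\log(1/h))$ for every $h$, and it is bounded on average for most $h$.

\item The same rates hold for the four-field formulation of \cite{HWX} built on these spaces, for all face spaces and all positive penalty parameters (Theorem \ref{thm:XG}).

\item The $n$-th singular value of the restriction operator is at most $(r/R)^{\gamma n^{1/(d-1)}}$ for large $n$ (Theorem \ref{thm:width}). This is the behavior of the Laplacian, and it is sharp. The best earlier bound that we know is $\exp(-\gamma n^{1/d})$ \cite{Ma}.
\end{enumerate}

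Since $\|\nabla Sf\|_0$ is equivalent to $\|f\|_{-1}$, no space of dimension $O(h^{-d})$ has an order better than $h^{k+1}$ for $f\in H^k(\Omega)$. We do not decide whether, for $d\ge3$, this exact order is attainable for every $h$ with a bounded number of functions per element.

We write $x\lesssim y$ if $x\le Cy$, where $C$ depends only on $\Omega$, $\alpha_0$, $\alpha_1$, the regularity constants of the mesh and the orders $k$, $t$, $\kappa$ introduced below. The constants $C_0$, $C_1$, $n_0$ and $\gamma$ depend only on $d$ and $\alpha_1/\alpha_0$.

\section{Preliminaries}\label{sec:prelim}

The norm of $H^s(\Omega)$ is $\|\cdot\|_s$, and $\|\cdot\|_{-1}$ is the norm of the dual of $H_0^1(\Omega)$. On a set $G$, the $L^2$ norm is $\|\cdot\|_G$ and the $H^k$ seminorm is $|\cdot|_{k,G}$. Functions in $H_0^1(\Omega)$ are extended by zero. The polynomials of degree at most $k$ form the space $\mathcal P_k$, and $\mathcal P_{-1}=\{0\}$.

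\subsection{DG notation}

Let $\mathcal T_h$ be a conforming, shape-regular and quasi-uniform simplicial mesh with largest diameter $h$. The hat function of a vertex $z$ is $\varphi_z$, and its support is $\omega_z$. Each face $e\in\mathcal E_h$ has a unit normal $\bm n_e$, which points outward on $\partial\Omega$. On an interior face $e=K^+\cap K^-$, with $\bm n_e$ pointing out of $K^+$, set
\[
\{v\}=\tfrac12(v^++v^-),\quad [v]_e=v^+-v^-,\quad
\{\bm q\}_e=\tfrac12(\bm q^++\bm q^-)\cdot\bm n_e,\quad [\bm q]=(\bm q^+-\bm q^-)\cdot\bm n_e .
\]
On a boundary face set $\{v\}=[v]_e=v$, $\{\bm q\}_e=\bm q\cdot\bm n_e$ and $[\bm q]=0$. The $L^2$ inner products on $\Omega$ and on $\mathcal E_h$ are $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$. For piecewise $H^1$ functions, integration by parts gives
\begin{equation}\label{eq:b}
b(\bm q,v):=(\nabla_hv,\bm q)-\langle[v]_e,\{\bm q\}_e\rangle
=-(v,\dv_h\bm q)+\langle\{v\},[\bm q]\rangle .
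\end{equation}

\paragraph{Dyadic cubes.} After a dilation, $\overline\Omega$ lies in a half-open cube $D_0$ of diameter $1/4$. Let $r_j=2^{-j}$, and let $\mathcal D_j$ be the partition of $D_0$ into $2^{jd}$ congruent cubes. The \emph{level} of $\mathcal T_h$ is the integer $j\ge0$ with $r_j/8<h\le r_j/4$. Each $D\in\mathcal D_j$ then contains a bounded number of vertices.

Every $f\in H^s(\Omega)$, $s\ge0$, has a $1$-periodic extension with comparable norm, which we also call $f$. We use the periodic norms
\[
\|f\|_{s,\#}^2=\sum_{\nu\in\mathbb Z^d}(1+|\nu|)^{2s}f_\nu^2,
\]
where $f_\nu$ are the coefficients of $f$ in the orthonormal basis $e_\nu(x)=\cos(2\pi\nu\cdot x)+\sin(2\pi\nu\cdot x)$.

\subsection{Harmonic functions and singular values}

For a ball $B\subset\R^d$, let $Z(B)$ consist of the functions in $H_0^1(B)$ that vanish outside $\Omega$. It is a closed subspace of $H_0^1(\Omega)$. The $\alpha$-harmonic functions in $B$ are
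\[
\cH(B)=\{v\in H^1(B):\ v=0\text{ in }B\setminus\Omega,\ \ (\alpha\nabla v,\nabla\phi)=0\ \ \forall\phi\in Z(B)\}.
\]
Their gradients form a closed subspace $\nabla\cH(B)$ of $L^2(B)^d$. For concentric balls with radii $r\le R$, restriction defines an operator of norm at most one,
\[
T_{R,r}:\nabla\cH(B_R)\to\nabla\cH(B_r).
\]

For a bounded operator $T$ between Hilbert spaces, let
\[
s_i(T)=\inf\{\|T|_Y\|:\operatorname{codim}Y<i\},\qquad \Delta_n(T)=s_1(T)\cdots s_n(T).
\]
If $T$ is compact, the $s_i(T)$ are its singular values, and the first $n-1$ left singular vectors approximate the image of the unit ball within $s_n(T)$. The number $\Delta_n(T)$ is the supremum of the factors by which $T$ multiplies $n$-dimensional volumes. This gives Horn's inequality \cite{Horn},
\begin{equation}\label{eq:horn}
\Delta_n(T_1T_2)\le\Delta_n(T_1)\Delta_n(T_2).
\end{equation}

\section{A Four Field Formulation with Adapted Spaces}\label{sec:XG}

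In this section the error of the whole family of methods is reduced to one local approximation problem.

\paragraph{Local spaces.} A \emph{family of local spaces of level $j$} assigns to each $D\in\mathcal D_j$ a ball $B_D=B_{r_j}(x_D)$ with $x_D\in D$, and a finite-dimensional space $W_D\subset H^1(B_D)$. Each $w\in W_D$ is required to vanish outside $\Omega$ and to satisfy $\dv(\alpha\nabla w)\in L^2(B_D\cap\Omega)$. We put
\begin{equation}\label{eq:E}
\|w\|_{*,D}^2=\|\nabla w\|_{B_D}^2+r_j^2\|\dv(\alpha\nabla w)\|_{B_D\cap\Omega}^2,\qquad
E_j(f)^2=\sum_{D\in\mathcal D_j}\inf_{w\in W_D}\|Sf-w\|_{*,D}^2 .
\end{equation}
The function $E_j$ is a seminorm on $L^2(\Omega)$. Since the balls have bounded overlap,
\begin{equation}\label{eq:trivial}
E_j(f)\le\Big(\sum_D\|Sf\|_{*,D}^2\Big)^{1/2}\lesssim\|f\|_{-1}+r_j\|f\|_0 .
\end{equation}

\paragraph{Finite element spaces.} Let $\mathcal T_h$ have level $j$. For a vertex $z\in D$ write $W_z=W_D$. Note that $\omega_z\subset\overline B_{r_j/2}(x_D)$ and $B_{r_j/2}(z)\subset B_D$. Following the partition of unity method \cite{MB}, define
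\[
V_h^c=\sum_z\varphi_zW_z+\operatorname{span}\{\varphi_z:z\notin\partial\Omega\}\subset H_0^1(\Omega),
\qquad V(K)=V_h^c|_K+\mathcal P_0 .
\]

The flux of $w\in W_z$ need not have normal traces in $L^2$, so we smooth it. Fix any $\vartheta>0$. The space $W_z$ is finite-dimensional, and $C^\infty(\overline\Omega)^d$ is dense in $H(\dv;\Omega)$. Hence there is a linear map $J_z:W_z\to C^\infty(\overline\Omega)^d$ with
\begin{equation}\label{eq:J}
\|J_zw+\alpha\nabla w\|_{\omega_z}+h\|\dv(J_zw+\alpha\nabla w)\|_{\omega_z}\le\vartheta\|w\|_{*,D}.
\end{equation}
Let $\mathcal B_K:L_0^2(K)\to H_0^1(K)^d$ be a linear right inverse of the divergence on functions of mean zero, with $\|\mathcal B_Kv\|_K\lesssim h\|v\|_K$. With the lowest order Raviart--Thomas space $\bm{RT}_0$, define
\[
\bm Q_h^c=\sum_z\varphi_zJ_zW_z+\bm{RT}_0+\sum_K\mathcal B_K\big(V(K)\cap L_0^2(K)\big)\subset H(\dv;\Omega),
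\qquad \bm Q(K)=\bm Q_h^c|_K .
\]
The discontinuous spaces are $V_h^{\rm dg}=\prod_KV(K)$ and $\bm Q_h^{\rm dg}=\prod_K\bm Q(K)$. By construction,
\begin{equation}\label{eq:dim}
\dim V(K)+\dim\bm Q(K)\le C(d)\Big(1+\max_{z\in K}\dim W_z\Big).
\end{equation}

\paragraph{The formulation.} The four-field method of \cite{HWX} seeks $(\bm p_h,\check p_h,u_h,\check u_h)\in\bm Q_h\times\check Q_h\times V_h\times\check V_h$ such that
\begin{equation}\label{eq:XG}
\left\{
\begin{aligned}
(c\bm p_h,\bm q)+b(\bm q,u_h)+\langle\check u_h,[\bm q]\rangle&=0&&\forall\bm q\in\bm Q_h,\\
b(\bm p_h,v)-\langle\check p_h,[v]_e\rangle&=-(f,v)&&\forall v\in V_h,\\
\langle\tau^{-1}\check p_h-[u_h]_e,\check q\rangle&=0&&\forall\check q\in\check Q_h,\\
\langle[\bm p_h]-\eta^{-1}\check u_h,\check v\rangle&=0&&\forall\check v\in\check V_h .
\end{aligned}
\right.
\end{equation}

\begin{lemma}\label{lem:div}
Let $\Pi_h$ be the $L^2$ projection onto $V_h^{\rm dg}$. For every $g\in L^2(\Omega)$ there is $\bm q\in\bm Q_h^c$ with $\dv\bm q=\Pi_hg$ and $\|\bm q\|_0\lesssim\|g\|_{-1}+h\|g\|_0$.
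\end{lemma}

\begin{proof}
Let $y$ be the piecewise constant function with $h^{-1}\langle[y]_e,[v]_e\rangle=(g,v)$ for all piecewise constant $v$. Put $|y|_h^2=h^{-1}\langle[y]_e,[y]_e\rangle$. Nodal averaging \cite{KP} gives $y^c\in H_0^1(\Omega)$ with $\|\nabla y^c\|_0+h^{-1}\|y-y^c\|_0\lesssim|y|_h$. From $|y|_h^2=(g,y^c)+(g,y-y^c)$ we get $|y|_h\lesssim\|g\|_{-1}+h\|g\|_0$.

Let $\bm q_0\in\bm{RT}_0$ have the normal components $h^{-1}[y]_e$. Then $\|\bm q_0\|_0\lesssim|y|_h$, and $\dv\bm q_0$ is the elementwise mean $\Pi_0g$. Take $\bm q=\bm q_0+\sum_K\mathcal B_K(\Pi_hg-\Pi_0g)$.
\end{proof}

\begin{theorem}\label{thm:XG}
Assume that
\begin{enumerate}
\item[(a)] $V_h^c\subset V_h\subset V_h^{\rm dg}$ and $\bm Q_h^c\subset\bm Q_h\subset\bm Q_h^{\rm dg}$;
\item[(b)] $\check Q_h$ and $\check V_h$ are finite-dimensional subspaces of $L^2(\mathcal E_h)$, possibly $\{0\}$;
\item[(c)] $\tau$ and $\eta$ are positive and constant on each face.
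\end{enumerate}
Then \eqref{eq:XG} has a unique solution, and the total error
\[
\operatorname{Err}_h(f):=\inf_{v\in V_h^c}\|\nabla(u-v)\|_0+\|\bm p-\bm p_h\|_0+\|u-u_h\|_0
+\|\tau^{-1/2}\check p_h\|_{\mathcal E_h}+\|\eta^{-1/2}\check u_h\|_{\mathcal E_h}
\]
satisfies
\begin{equation}\label{eq:XGerr}
\operatorname{Err}_h(f)\lesssim E_j(f)+\vartheta\|f\|_0 .
\end{equation}
The constant does not depend on the local spaces, the face spaces, $\tau$ or $\eta$.
\end{theorem}

\begin{proof}
Write $\mathcal R=E_j(f)+\vartheta\|f\|_0$. For $z\in D$, let $w_z\in W_D$ attain the infimum in \eqref{eq:E}. Then $\|w_z\|_{*,D}\le\|u\|_{*,D}$.

First we approximate $u$. For an interior vertex let $a_z$ be the mean of $u-w_z$ over $B_D$, and for a boundary vertex let $a_z=0$. In the second case $u-w_z$ vanishes on a fixed fraction of $B_D$, because $\Omega$ is Lipschitz. In both cases Poincar\'e's inequality gives $\|u-w_z-a_z\|_{B_D}\lesssim h\|\nabla(u-w_z)\|_{B_D}$. The function $v^*=\sum_z\varphi_z(w_z+a_z)$ lies in $V_h^c$, and $u-v^*=\sum_z\varphi_z(u-w_z-a_z)$. Therefore $\|\nabla(u-v^*)\|_0\lesssim E_j(f)$.

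Next we approximate $\bm p$. Let $\bm q_1=\sum_z\varphi_zJ_zw_z$. The product rule, \eqref{eq:J} and \eqref{eq:trivial} give
\[
\|\bm p-\bm q_1\|_0+h\|\dv(\bm p-\bm q_1)\|_0\lesssim\mathcal R .
\]
Apply Lemma \ref{lem:div} to $g=\dv(\bm p-\bm q_1)$, for which $\|g\|_{-1}\lesssim\|\bm p-\bm q_1\|_0$, and add the resulting field to $\bm q_1$. We obtain $\bm q^*\in\bm Q_h^c$ with $\|\bm p-\bm q^*\|_0\lesssim\mathcal R$ and $(\dv\bm q^*,v)=(f,v)$ for all $v\in V_h$.

Now we use an identity of Prager--Synge type \cite{PS}. Consider any solution of \eqref{eq:XG}, and put $\bm e=\bm p_h-\bm q^*$. By \eqref{eq:b}, $b(\bm q,v^*)=(\nabla v^*,\bm q)$ and $b(\bm q^*,v)=-(f,v)$. The second and third equations therefore give
\[
b(\bm e,u_h-v^*)=\langle\check p_h,[u_h]_e\rangle=\|\tau^{-1/2}\check p_h\|_{\mathcal E_h}^2 .
\]
The fourth gives $\langle\check u_h,[\bm e]\rangle=\|\eta^{-1/2}\check u_h\|_{\mathcal E_h}^2$. Taking $\bm q=\bm e$ in the first equation, we find
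\[
(c\bm e,\bm e)+\|\tau^{-1/2}\check p_h\|_{\mathcal E_h}^2+\|\eta^{-1/2}\check u_h\|_{\mathcal E_h}^2
=-(c\bm q^*+\nabla v^*,\bm e)\lesssim\mathcal R\|\bm e\|_0 ,
\]
since $c\bm p+\nabla u=0$. This bounds the terms with $\bm p_h$, $\check p_h$ and $\check u_h$.

Finally, Lemma \ref{lem:div} provides $\bm q\in\bm Q_h^c$ with $\dv\bm q=u_h-v^*$ and $\|\bm q\|_0\lesssim\|u_h-v^*\|_0$. The first equation then reads $\|u_h-v^*\|_0^2=(c\bm p_h+\nabla v^*,\bm q)$, so $\|u_h-v^*\|_0\lesssim\mathcal R$. This proves \eqref{eq:XGerr}. For $f=0$ it shows that the solution vanishes. The system is square, so it is uniquely solvable.
\end{proof}

\section{Analysis of the Local Spaces}\label{sec:local}

It remains to make $E_j(f)$ small with spaces $W_D$ of small dimension. We first treat harmonic functions and two radii, then all radii at once, and then the right-hand side.

\subsection{The sharp width estimate}

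\begin{lemma}\label{lem:shell}
Let $0<\delta\le1/4$ and $r=(1-\delta)R$. Then $T_{R,r}$ is compact, and $s_i(T_{R,r})\le1/2$ for $i>C_1\delta^{1-d}$.
\end{lemma}

\begin{proof}
Let $\chi$ equal one on $B_{r+\delta R/3}$ and zero outside $B_{R-\delta R/3}$, with $|\nabla\chi|\le3/(\delta R)$. For $v\in\cH(B_R)$, testing with $\chi^2v\in Z(B_R)$ gives Caccioppoli's inequality
\[
\|\nabla v\|_{B_r}\le2(\alpha_1/\alpha_0)^{1/2}\|v\nabla\chi\|_{B_R}.
\]
Let $0<\theta<1/3$ and take a grid of cubes of diameter $\theta\delta R$. The cubes that meet the support of $\nabla\chi$ lie in $B_R\setminus B_r$, so there are at most $C(d)\theta^{-d}\delta^{1-d}$ of them. If $v$ has mean zero on each of these cubes, Poincar\'e's inequality gives $\|v\nabla\chi\|_{B_R}\le3\theta\|\nabla v\|_{B_R}$.

Thus $T_{R,r}$ has norm at most $6\theta(\alpha_1/\alpha_0)^{1/2}$ on a subspace of codimension at most $C(d)\theta^{-d}\delta^{1-d}$. Compactness follows as $\theta\to0$. The choice $\theta=(\alpha_0/\alpha_1)^{1/2}/12$ gives the second claim.
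\end{proof}

\begin{theorem}\label{thm:width}
There are $n_0$ and $\gamma>0$ such that, for every center, all $R\ge2r$ and all $n\ge n_0$,
\begin{equation}\label{eq:width}
\Delta_n(T_{R,r})\le(r/R)^{\gamma n^{d/(d-1)}},\qquad
s_n(T_{R,r})\le(r/R)^{\gamma n^{1/(d-1)}} .
\end{equation}
\end{theorem}

\begin{proof}
Define $\delta$ by $C_1\delta^{1-d}=n/2$, and choose $n_0$ so that $\delta\le1/4$ for $n\ge n_0$. Let $R_l=(1-\delta)^lR$. All singular values of $T_{R_l,R_{l+1}}$ are at most one. By Lemma \ref{lem:shell}, at least half of the first $n$ are at most $1/2$. Hence
\[
\Delta_n(T_{R_l,R_{l+1}})\le2^{-n/2}.
\]
Let $m$ be the largest integer with $R_m\ge r$. Since $|\log(1-\delta)|\le4\delta/3<\log(R/r)$, we have $m\ge\log(R/r)/(3\delta)$. The operator $T_{R,r}$ is the product of these $m$ restrictions and the contraction $T_{R_m,r}$. So \eqref{eq:horn} gives
\[
\Delta_n(T_{R,r})\le2^{-nm/2}\le(r/R)^{n\log2/(6\delta)} .
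\]
This is the first estimate, with $\gamma=(\log2)/(6(2C_1)^{1/(d-1)})$. The second follows from $s_n^n\le\Delta_n$.
\end{proof}

\begin{remark}
For $\alpha=I$ and $B_R\subset\Omega$, the singular vectors are the gradients of the homogeneous harmonic polynomials. Degree $l\ge1$ gives the singular value $(r/R)^{l-1+d/2}$, and the number of independent harmonic polynomials of degree at most $l$ is of order $l^{d-1}$. So \eqref{eq:width} is sharp both in $n$ and in $r/R$, up to the value of $\gamma$.
\end{remark}

\subsection{Taylor spaces}

Fix $x\in D_0$ and write $B^i=B_{r_i}(x)$, so that $\overline\Omega\subset B^0$. Let $\kappa\ge1$ and $\Lambda\ge1$. We call $P\subset\cH(B^j)$ a \emph{Taylor space at $(x,j)$ of order $\kappa$ and constant $\Lambda$} if
\begin{equation}\label{eq:taylor}
\inf_{w\in P}\|\nabla(v-w)\|_{B^j}\le\Lambda\,2^{-\kappa(j-i)}\|\nabla v\|_{B^i}
\qquad\text{for all }0\le i\le j,\ v\in\cH(B^i).
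\end{equation}
Harmonic polynomials have this property for the Laplacian. Analogues are known for periodic and for stationary random coefficients \cite{AL,AKM}. For a general coefficient, Theorem \ref{thm:width} gives a good space for each single $i$, and the difficulty is to serve all $i$ with one space. We give three constructions.

\begin{lemma}\label{lem:blocks}
For all $x$, $j$, $\kappa$ and every integer $m\ge1$, there is a Taylor space of order $\kappa$ with
\[
\dim P\le C_0\,m\,\kappa^{d-1},\qquad \Lambda=r_j^{-\kappa2^{-m}} .
\]
\end{lemma}

\begin{proof}
For $j=0$ take $P=\{0\}$. Otherwise let $l_\mu=\lceil j2^{-\mu}\rceil$ for $0\le\mu\le m$. Let $n$ be the least integer with $n\ge n_0$ and $\gamma n^{1/(d-1)}\ge2\kappa$. For $1\le\mu\le m$, Theorem \ref{thm:width} gives $P_\mu\subset\cH(B^j)$ with $\dim P_\mu<n$ and
\[
\inf_{w\in P_\mu}\|\nabla(v-w)\|_{B^j}\le2^{-2\kappa l_\mu}\|\nabla v\|_{B^{j-l_\mu}}\qquad\forall v\in\cH(B^{j-l_\mu}).
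\]
Put $P=P_1+\dots+P_m$. If $l_\mu\le j-i\le l_{\mu-1}$, then $B^{j-l_\mu}\subset B^i$ and $j-i\le2l_\mu$, so \eqref{eq:taylor} holds with constant one. If $j-i<l_m$, then $j-i\le j2^{-m}$, and $w=0$ satisfies \eqref{eq:taylor} with the stated $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:most}
For all $x$ and $\kappa$ there are Taylor spaces $P_j(x)$ at $(x,j)$, $j\ge1$, of order $\kappa$ and constant $\sqrt2$, such that
\[
\sum_{j=1}^J\dim P_j(x)\lesssim J\qquad\text{for every }J\ge1 .
\]
\end{lemma}

\begin{proof}
On $\nabla\cH(B^j)$ define
\[
\Gamma_j=\sum_{i=0}^j4^{\kappa(j-i)}T_{r_i,r_j}T_{r_i,r_j}^* .
\]
Then $\Gamma_0=I$ and $\Gamma_j=I+4^\kappa T_j\Gamma_{j-1}T_j^*$, where $T_j=T_{r_{j-1},r_j}$. In particular $\Gamma_j-I$ is compact and positive semidefinite. Let $N_j$ be the number of eigenvalues of $\Gamma_j$ that exceed $2$. Choose $P_j(x)$ of dimension $N_j$ so that its gradients span the corresponding eigenvectors. If $\Pi$ is the projection onto their orthogonal complement, then
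\[
\|2^{\kappa(j-i)}\Pi T_{r_i,r_j}\|^2\le\|\Pi\Gamma_j\Pi\|\le2 ,
\]
which is \eqref{eq:taylor}.

Let $\Phi_j=\sum_{l\le N_j}\log(s_l(\Gamma_j)/2)$. Then $\Phi_j\ge0$, $\Phi_0=0$, and $\Delta_n(\Gamma_j)\le2^ne^{\Phi_j}$ for every $n$. Write $N=N_j$. Since $\lambda/2\le\lambda-1$ for $\lambda>2$, inequality \eqref{eq:horn} gives
\[
e^{\Phi_j}\le\Delta_N(\Gamma_j-I)\le4^{\kappa N}\Delta_N(T_j)^2\,2^Ne^{\Phi_{j-1}} .
\]
We always have $\Delta_N(T_j)\le1$, and $\Delta_N(T_j)\le2^{-\gamma N^{d/(d-1)}}$ if $N\ge n_0$. This exponent is superlinear in $N$. Hence there is $C_\kappa$, depending only on $\kappa$, $\gamma$, $n_0$ and $d$, with
\[
\Phi_j-\Phi_{j-1}+N_j\le C_\kappa .
\]
Summing over $j$ and using $\Phi_J\ge0$ gives $\sum_{j\le J}N_j\le C_\kappa J$.
\end{proof}

In the plane, one space of bounded dimension serves all radii. It is modeled on the formal powers of Bers \cite{Bers}.

\begin{lemma}\label{lem:plane}
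Let $A$ be a measurable symmetric matrix on $\R^2$ whose eigenvalues lie between two positive constants, with $A=I$ outside some disc. There is $\Theta\ge1$, depending only on these constants, with the following property. For every $N\ge1$ there is a space $Y_N$ of solutions of $\dv(A\nabla w)=0$ in $\R^2$, with $\dim Y_N\le2N$, such that
\[
\inf_{w\in Y_N}\|\nabla(v-w)\|_{B_r(y)}\le C_N(r/R)^{N/\Theta}\|\nabla v\|_{B_R(y)}
\]
for all $y$, all $r\le R$ and all solutions $v\in H^1(B_R(y))$. The constant $C_N$ depends only on $N$ and the eigenvalue bounds.
\end{lemma}

\begin{proof}
Identify $\R^2$ with $\mathbb C$, and let $\mathbb D$ be the open unit disc. A solution $v$ in a disc or in the plane has a conjugate $\tilde v$, whose gradient is $A\nabla v$ rotated by $\pi/2$. The maps $F=v+i\tilde v$ form a real vector space. They are $\Theta$-quasiregular, because $\det DF=A\nabla v\cdot\nabla v$. We use the following facts from \cite[Chapters 3 and 5]{AIM}.
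\begin{enumerate}
\item[(i)] $F=\Psi\circ\chi$, with $\Psi$ holomorphic and $\chi$ a $\Theta$-quasiconformal homeomorphism of $\mathbb C$. Consequently, the winding number of $F$ along a Jordan curve free of zeros counts the enclosed zeros with positive multiplicities.
\item[(ii)] Given $\rho>0$, normalize $\chi$ by $\chi(y)=0$ and $\min_{\partial B_\rho(y)}|\chi|=1$. Then $\chi(B_\rho(y))\supset\mathbb D$, and $\chi(B_s(y))\subset C(s/\rho)^{1/\Theta}\mathbb D$ for $s\le\rho$, with $C=C(\Theta)$.
\item[(iii)] $|F-F(y)|\le C(\Theta)\|DF\|_{B_R(y)}$ in $B_{R/2}(y)$.
\end{enumerate}

\emph{The space.} For a complex polynomial $\pi$ of degree less than $N$, solve $\dv(A\nabla w)=-\dv((A-I)\nabla\operatorname{Re}\pi)$ with $\nabla w\in L^2(\R^2)^2$. Let $F_\pi$ be the map associated with $\operatorname{Re}\pi+w$. Near infinity $F_\pi-\pi$ is holomorphic with a square integrable derivative, so we can fix the additive constant by $F_\pi-\pi\to0$. The maps $F_\pi$ form a real space $\mathcal F$ of dimension $2N$. Let $Y_N=\operatorname{Re}\mathcal F$.

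If $\pi$ is constant, then $F_\pi=\pi$. Otherwise the factor $\Psi$ of $F_\pi$ is entire and tends to infinity, so it is a polynomial. The winding number along large circles shows that its degree is $\deg\pi$. Thus a nonzero member of $\mathcal F$ has at most $N-1$ zeros, counted with multiplicity. It follows that interpolation at $N$ distinct points is uniquely solvable in $\mathcal F$.

\emph{A bound for the interpolant.} All balls are now centered at $y$. By (ii) with $\rho=R/2$, there is $\theta=\theta(\Theta)<1/2$ such that every normalized $\chi$ maps $B_{\theta R}$ into $\frac12\mathbb D$. If $2r>\theta R$, the lemma holds with $w=0$, so assume $2r\le\theta R$. By (iii), after subtracting a constant and scaling, we may assume that $|F|\le1$ in $B_{R/2}$. It then suffices to prove the bound $C_N(r/R)^{N/\Theta}$.

Let $G\in\mathcal F$ interpolate $F$ at $N$ distinct points of $B_r$. We claim that
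\begin{equation}\label{eq:G}
|G|\le(9N)^N\quad\text{in }B_{\theta R}.
\end{equation}
Assume $G\ne0$ and write $G=\Psi\circ\chi$, normalized with $\rho=R/2$. Choose $s\in(1/2,1)$ at distance at least $1/(4N)$ from the moduli of the zeros of the polynomial $\Psi$. For such a zero $a$, for $|\zeta|=s$ and for $|\zeta'|\le1$, we have $|\zeta'-a|\le|\zeta-a|+2\le9N|\zeta-a|$. Hence
\[
\sup_{\mathbb D}|\Psi|\le(9N)^N\min_{|\zeta|=s}|\Psi| .
\]
Suppose that this minimum exceeds one. Then $|G|>|F|$ on the Jordan curve $\chi^{-1}(\{|\zeta|=s\})\subset B_{R/2}$. So $G-F$ has the same winding number there as $G$, which is at most $N-1$. But the curve encloses $N$ zeros of $G-F$, contradicting (i). This proves \eqref{eq:G}.

\emph{The remainder.} Write $F-G=\Psi_1\circ\chi_1$, normalized with $\rho=\theta R$. Then $|\Psi_1|\le M:=1+(9N)^N$ in $\mathbb D$, and $\chi_1(B_{2r})\subset\beta\mathbb D$ with $\beta=C(r/R)^{1/\Theta}$. If $\beta\le1/2$, then $\Psi_1$ has $N$ zeros in $\beta\mathbb D$. Dividing by their Blaschke product and using the maximum principle, we get $|F-G|\le M(3\beta)^N$ in $B_{2r}$. If $\beta>1/2$, this bound follows directly from \eqref{eq:G}. Caccioppoli's inequality for $\operatorname{Re}(F-G)$ on $B_r\subset B_{2r}$ completes the proof.
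\end{proof}

\begin{lemma}\label{lem:2d}
Let $d=2$. For all $x$, $j$ and $\kappa$ there is a Taylor space of order $\kappa$ with $\dim P\lesssim1$ and $\Lambda\lesssim1$.
\end{lemma}

\begin{proof}
There is $r_*\in(0,1]$, depending only on $\Omega$, such that after a rigid motion $\Omega\cap B_{r_*}(x)$ is the part of $B_{r_*}(x)$ above the graph $\Sigma$ of a Lipschitz function $\psi$ on $\R$. The graph may miss the ball. The map $\varrho(y)=(y_1,2\psi(y_1)-y_2)$ is a bi-Lipschitz involution that fixes $\Sigma$. There is $L\ge1$, depending only on $\Omega$, such that $\varrho(B_\rho(x))\subset B_{L\rho}(x)$ whenever $B_\rho(x)$ meets $\Sigma$.

Extend $\alpha$ by $I$ outside $\Omega$. Let $A=\alpha$ above $\Sigma$, and $A=(D\varrho\,\alpha\,D\varrho^T)\circ\varrho$ below $\Sigma$, so that the energy of $A$ is invariant under $\varrho$. Then reset $A=I$ outside $B_{r_*}(x)$. Apply Lemma \ref{lem:plane} with $N=\lceil\Theta\kappa\rceil$.

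If $L^2r_j>r_*$ or $B^j\cap\Omega=\emptyset$, take $P=\{0\}$. Otherwise, if $B^j\subset\Omega$, take $P=Y_N|_{B^j}$. In the remaining case $B^j$ meets $\Sigma$, and we let $P$ consist of the odd parts $\frac12(w-w\circ\varrho)$, $w\in Y_N$, restricted to $B^j\cap\Omega$ and extended by zero. In all cases $P\subset\cH(B^j)$. In the first case \eqref{eq:taylor} is immediate.

In the other two cases, let $v\in\cH(B^i)$ and $R=\min\{r_i,r_*\}\ge r_*r_i$. If $R<L^2r_j$, take $w=0$. Otherwise put $v^o=v-v\circ\varrho$ if $B_{R/L}(x)$ meets $\Sigma$, and $v^o=v$ if it does not. Then $v^o$ solves $\dv(A\nabla v^o)=0$ in $B_{R/L}(x)$ and agrees with $v$ in $\Omega$. Lemma \ref{lem:plane} gives $w\in Y_N$ with
\[
\|\nabla(v^o-w)\|_{B_{Lr_j}(x)}\lesssim(r_j/R)^\kappa\|\nabla v\|_{B^i}.
\]
If $B^j\subset\Omega$, this is \eqref{eq:taylor}. If $B^j$ meets $\Sigma$, then $v^o$ is odd, and \eqref{eq:taylor} follows by taking the odd part of $v^o-w$.
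\end{proof}

\subsection{Approximation of the solution}

\begin{lemma}\label{lem:approx}
Let $k\ge0$ be an integer and $\kappa=2k+d+2$. For each $D\in\mathcal D_j$, let $P_D$ be a Taylor space at $(x_D,j)$ of order $\kappa$ and constant $\Lambda$, and set
\[
W_D=P_D+(S\mathcal P_{k-1})|_{B_D}.
\]
Then $E_j(f)\lesssim\Lambda r_j^{k+1}\|f\|_k$ for all $f\in H^k(\Omega)$.
\end{lemma}

\begin{proof}
Extend $f$ periodically. Fix $D$ and write $B^i=B_{r_i}(x_D)$. Let $\pi_i$ be the $L^2(B^i)$ projection of $f$ onto $\mathcal P_{k-1}$, and let $g=f-\pi_j$. We have $\|f-\pi_i\|_{B^i}\lesssim r_i^k|f|_{k,B^i}$ and $\|\pi_j-\pi_i\|_{B^j}\le\|f-\pi_i\|_{B^j}$. For members of $\mathcal P_{k-1}$, the $L^2$ norm grows at most by a factor $C2^{(j-i)(k+d/2)}$ from $B^j$ to $B^i$. Therefore
\begin{equation}\label{eq:g}
\|g\|_{B^i}\lesssim2^{(j-i)(2k+d/2)}r_j^k|f|_{k,B^i},\qquad0\le i\le j .
\end{equation}

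Let $y_i\in Z(B^i)$ solve $(\alpha\nabla y_i,\nabla\phi)=(g,\phi)$ for all $\phi\in Z(B^i)$. Then $y_0=Sg$ and $\|\nabla y_i\|_0\lesssim r_i\|g\|_{B^i}$. For $1\le i\le j$, the difference $y_{i-1}-y_i$ belongs to $\cH(B^i)$. Let $w_i\in P_D$ be its approximation from \eqref{eq:taylor}, and put $w=S\pi_j+\sum_{i=1}^jw_i\in W_D$. On $B^j$ we have
\[
Sf-w=y_j+\sum_{i=1}^j(y_{i-1}-y_i-w_i),
\]
and $-\dv(\alpha\nabla(Sf-w))=g$ in $B^j\cap\Omega$. With \eqref{eq:g} and the choice of $\kappa$, this gives
\[
\|Sf-w\|_{*,D}\lesssim\Lambda\sum_{i=0}^j2^{-\kappa(j-i)}r_i\|g\|_{B^i}
\lesssim\Lambda r_j^{k+1}\sum_{i=0}^j2^{-(j-i)(1+d/2)}|f|_{k,B^i}.
\]
A point lies in at most $C2^{d(j-i)}$ of the balls $B_{r_i}(x_D)$, $D\in\mathcal D_j$. So the $\ell^2$ norm over $D$ of $|f|_{k,B^i}$ is at most $C2^{(j-i)d/2}\|f\|_k$. The triangle inequality in $\ell^2$ and $\sum_{i\le j}2^{-(j-i)}\le2$ finish the proof.
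\end{proof}

\section{Error Estimates}\label{sec:error}

\subsection{Spaces generated by finitely many solutions}

We now show that the local spaces need not be computed one at a time. A few random global solutions capture all of them, on all levels. For an integer $t\ge3d+3$, consider the Gaussian field
\begin{equation}\label{eq:xi}
\xi=\sum_{\nu\in\mathbb Z^d}g_\nu\psi_\nu,\qquad\psi_\nu=(1+|\nu|)^{-t}e_\nu ,
\end{equation}
with independent standard normal variables $g_\nu$. Its law does not depend on $\alpha$ or on the mesh, and $\xi\in L^2(\Omega)$ almost surely. The sampling argument below is the randomized range finder of \cite{HMT}, which was applied to local oversampling problems in \cite{BS}.

\begin{theorem}\label{thm:random}
For every integer $t\ge3d+3$ there is an integer $n\le C_0t^d$, depending only on $t$, $d$ and $\alpha_1/\alpha_0$, with the following property. Let $\xi_1,\dots,\xi_n$ be independent copies of \eqref{eq:xi} and let $u_l=S\xi_l$. On every level take $x_D$ to be the center of $D$ and
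\[
W_D=\operatorname{span}\{u_1,\dots,u_n\}|_{B_D}.
\]
Let $\sigma\ge1$. With probability at least $1-4n^{3/2}/\sigma$, every method of Theorem \ref{thm:XG} with $\vartheta\le h^{t+1}$ satisfies
\begin{equation}\label{eq:random}
\operatorname{Err}_h(f)\lesssim\sigma^2h^{(s+1)\left(1-\frac{3d+3}{t+1}\right)}\|f\|_s
\end{equation}
simultaneously for all meshes $\mathcal T_h$, all $s\in[0,t]$ and all $f\in H^s(\Omega)$. In particular, \eqref{eq:random} holds almost surely for some finite $\sigma$.
\end{theorem}

\begin{proof}
Let $X$ be the periodic Sobolev space with norm $\|\cdot\|_{t,\#}$. The functions $\psi_\nu$ form an orthonormal basis of $X$. Fix $j$ and $D\in\mathcal D_j$, write $r=r_j$, and define
\[
Mf=(\nabla Sf,\ rf)\in L^2(B_D)^d\times L^2(B_D\cap\Omega).
\]
Then $\|Mf\|=\|Sf\|_{*,D}\lesssim\|f\|_0$.

\emph{Step 1: $M$ is close to an operator of bounded rank.} Use Lemma \ref{lem:blocks} with $\kappa=2t+d+2$ and $m=\lceil\log_2\kappa\rceil$, so that $\Lambda\le r^{-1}$. Then apply Lemma \ref{lem:approx} with $k=t$. The resulting space on $B_D$ has dimension at most $n$, for some $n\le C_0t^d$ that does not depend on $D$ or $j$. Hence there is an orthogonal projection $\Pi$ of rank at most $n$ with $\|(I-\Pi)Mf\|\lesssim r^t\|f\|_{t,\#}$.

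Apply this bound to $\psi_\nu$ for $|\nu|\le1/r$, and use $\|M\psi_\nu\|\lesssim(1+|\nu|)^{-t}$ for $|\nu|>1/r$. We get $\sum_\nu\|(I-\Pi)M\psi_\nu\|^2\lesssim r^{2t-d}$. Let $f_1,\dots,f_n$ be the first $n$ right singular vectors of $M:X\to L^2\times L^2$, and let $\Pi_X$ be the orthogonal projection onto their span. The truncated singular value decomposition is optimal in the Hilbert--Schmidt norm, so
\[
\beta:=\|M(I-\Pi_X)\|_{\rm HS}\lesssim r^{t-d/2}.
\]

\emph{Step 2: sampling on one cube.} Let $g_{l\nu}$ be the coefficients of $\xi_l$ in \eqref{eq:xi}, and put
\[
G_{il}=\sum_\nu g_{l\nu}(\psi_\nu,f_i)_X,\qquad y_l=\sum_\nu g_{l\nu}M(I-\Pi_X)\psi_\nu .
\]
The $n\times n$ matrix $G$ has independent standard normal entries. Moreover $\mathbb E\|y_l\|^2=\beta^2$ and $M\xi_l=\sum_iG_{il}Mf_i+y_l$. Given $f\in X$, define $a\in\R^n$ by $(Ga)_i=(f,f_i)_X$. Then
\[
Mf-\sum_la_lM\xi_l=M(I-\Pi_X)f-\sum_la_ly_l ,
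\]
and therefore
\begin{equation}\label{eq:sample}
\inf_{w\in W_D}\|Sf-w\|_{*,D}\le\Big(\beta+\|G^{-1}\|\Big(\sum_l\|y_l\|^2\Big)^{1/2}\Big)\|f\|_{t,\#}.
\end{equation}

We have $\|G^{-1}\|^2\le\sum_id_i^{-2}$, where $d_i$ is the distance from the $i$-th row of $G$ to the span of the other rows. Each $d_i$ is distributed as the modulus of a standard normal variable. Hence $\mathbb P(\|G^{-1}\|>\lambda)\le n^{3/2}/\lambda$. By Markov's inequality, $\mathbb P(\sum_l\|y_l\|^2>\lambda^2\beta^2)\le n/\lambda^2$. Take $\lambda=\sigma r^{-d-1}$. Outside an event of probability at most $2n^{3/2}r^{d+1}/\sigma$, the right-hand side of \eqref{eq:sample} is at most $C\sigma^2r^{t-d/2-2d-2}\|f\|_{t,\#}$ for all $f\in X$.

\emph{Step 3: all cubes and all levels.} Level $j$ has $r_j^{-d}$ cubes, so the union of the exceptional events has probability at most $2n^{3/2}\sigma^{-1}\sum_jr_j=4n^{3/2}/\sigma$. Outside this union, summing the squares over $D$ gives
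\begin{equation}\label{eq:smooth}
E_j(f)\lesssim\sigma^2r_j^{t-3d-2}\|f\|_{t,\#}=\sigma^2\ell^{\,t+1}\|f\|_{t,\#},
\qquad\ell:=r_j^{1-\frac{3d+3}{t+1}}\in[r_j,1],
\end{equation}
for all $j$ and all $f\in X$.

\emph{Step 4: less regular data.} Extend $f\in H^s(\Omega)$ periodically and split it as $f=f'+f''$, where $f'$ contains the frequencies $|\nu|\le1/\ell$. Then
\[
\|f'\|_{t,\#}\lesssim\ell^{\,s-t}\|f\|_s,\qquad\|f''\|_{-1}+r_j\|f''\|_0\lesssim\ell^{\,s+1}\|f\|_s .
\]
Apply \eqref{eq:smooth} to $f'$ and \eqref{eq:trivial} to $f''$. This gives $E_j(f)\lesssim\sigma^2\ell^{\,s+1}\|f\|_s$, and Theorem \ref{thm:XG} yields \eqref{eq:random}.
\end{proof}

\begin{remark}
Given $k$ and $\varepsilon>0$, a large $t$ gives the order $h^{k+1-\varepsilon}$ for $f\in H^k(\Omega)$. It also gives the full order $h^{k+1}$ for $f\in H^{k+\varepsilon}(\Omega)$. By \eqref{eq:dim}, the number of shape functions per element is independent of $h$ in both cases.
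\end{remark}

\subsection{The limiting case $\varepsilon=0$}

\begin{theorem}\label{thm:limit}
Let $k\ge0$ be an integer. There are families of local spaces for which every method of Theorem \ref{thm:XG} with $\vartheta\le h^{k+1}$ satisfies
\begin{equation}\label{eq:optimal}
\operatorname{Err}_h(f)\lesssim h^{k+1}\|f\|_k\qquad\forall f\in H^k(\Omega).
\end{equation}
They can be chosen to satisfy any one of the following bounds.
\begin{enumerate}
\item If $d=2$, then $\dim V(K)+\dim\bm Q(K)\lesssim1$ for every mesh and every element $K$.
\item If $d\ge2$, then $\dim V(K)+\dim\bm Q(K)\lesssim\log\log(1/h)$ for every mesh and every element $K$.
\item If $d\ge2$ and $0<\delta<1$, then
\[
\dim V_h^{\rm dg}+\dim\bm Q_h^{\rm dg}\lesssim\delta^{-1}h^{-d}
\]
for every mesh whose level lies in a set $\mathcal G$. The set $\mathcal G$ contains at least $(1-\delta)J$ of the levels $1,\dots,J$, for every $J$.
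\end{enumerate}
\end{theorem}

\begin{proof}
Let $\kappa=2k+d+2$. By Lemma \ref{lem:approx} and Theorem \ref{thm:XG}, the estimate \eqref{eq:optimal} holds as soon as the Taylor spaces have $\Lambda\lesssim1$. By \eqref{eq:dim}, it remains to count their dimensions.

The first statement follows from Lemma \ref{lem:2d}. For the second, use Lemma \ref{lem:blocks} with $m=\lceil\log_2(j+2)\rceil$. Then $\Lambda\le2^\kappa$, and $m\lesssim\log\log(1/h)$ because $h\le r_j/4$.

For the third, use Lemma \ref{lem:most}. Choose $x_D\in D$ so that $\dim P_j(x_D)$ is minimal, and let $\bar N_j$ be the average of these minima over $D\in\mathcal D_j$. Fix $J$. For $j\le J$, each cube of level $j$ contains the same number of centers of cubes of level $J$. So $\bar N_j$ is at most the average of $\dim P_j(x)$ over all these centers. Lemma \ref{lem:most} then gives $\sum_{j=1}^J\bar N_j\le C_\kappa J$. By Markov's inequality, the set $\mathcal G=\{j:\bar N_j\le C_\kappa/\delta\}$ contains at least $(1-\delta)J$ of the levels $1,\dots,J$. For $j\in\mathcal G$ we have $\sum_D\dim W_D\lesssim\delta^{-1}2^{jd}$. Each cube contains a bounded number of vertices, and the claim follows.
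\end{proof}

\section{Relation with Existing Methods}\label{sec:relation}

\paragraph{Methods of the four-field family.} By C\'ea's lemma, the first term of $\operatorname{Err}_h(f)$ bounds the energy error of the conforming Galerkin method in $V_h^c$. The choice $\bm Q_h=\bm Q_h^c$, $V_h=V_h^{\rm dg}$ with trivial face spaces is a mixed method. With $\bm Q_h=\bm Q_h^{\rm dg}$ and $V_h=V_h^{\rm dg}$, the algebraic eliminations in \cite[Section 6]{HWX} apply. Removing $\check p_h$ gives methods of HDG type, removing $\check u_h$ gives methods of WG type, and removing both gives local DG methods. Theorems \ref{thm:random} and \ref{thm:limit} cover all of these, with no relation required between $\tau$, $\eta$ and $h$.

\paragraph{Multiscale methods.} Table \ref{tab:compare} compares the numbers of shape functions that are active on one element when $\alpha$ is an arbitrary bounded measurable coefficient.

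\begin{table}[ht]
\centering
\begin{tabular}{l|c|c}
\hline
space & functions per element & order for $f\in H^k$\\
\hline
adaptive local basis \cite{GGS} & $|\log h|^{d+1}$ & $h$ \ $(k=0)$\\
optimal local spaces \cite{BL,Ma} & $|\log h|^{d}$ & $h$ \ $(k=0)$\\
localized orthogonal decomposition \cite{MP,Maier} & $|\log h|^{d}$ & $h^{k+1}$\\
super-localization \cite{HP}, conjectured & $|\log h|^{d-1}$ & $h$ \ $(k=0)$\\
\hline
Theorem \ref{thm:random} & $O(1)$ & $h^{k+1-\varepsilon}$\\
Theorem \ref{thm:limit}, $d=2$ & $O(1)$ & $h^{k+1}$\\
Theorem \ref{thm:limit}, $d\ge3$ & $\log\log(1/h)$ & $h^{k+1}$\\
Theorem \ref{thm:limit}, $d\ge3$, most $h$ & $O(1)$ on average & $h^{k+1}$\\
\hline
\end{tabular}
\caption{Size and order of spaces for rough coefficients}
\label{tab:compare}
\end{table}

The earlier spaces are computed from $\alpha$ on small patches. Our shape functions have local supports but depend on $\alpha$ in all of $\Omega$, as in \cite{OZ,EGHE}. In Theorem \ref{thm:random} this information is obtained from $n$ global solves, independently of $h$. We have assumed that these solves are exact, and we have not studied the conditioning of the resulting bases. All constants, including $n$, depend on the contrast $\alpha_1/\alpha_0$.

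\section{Conclusion}

For an arbitrary bounded measurable coefficient, finitely many solutions multiplied by hat functions approximate all solutions with an order arbitrarily close to the optimal one. The exact order needs a bounded number of shape functions per element in the plane, and at most $O(\log\log(1/h))$ in higher dimensions. The same spaces give these rates for the conforming, mixed, HDG, WG and local DG members of the four-field family, uniformly in the penalty parameters. For $d\ge3$ the factor $\log\log(1/h)$ can be removed on average for most mesh sizes. Whether it can be removed for all of them remains open.

\end{document}
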